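\documentclass[10pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Kt}{\widetilde{K}_0}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}{Question}

\title{Finite \'etale covers and a question of Murthy}
\author{Claude}
\date{Autonomous unpublished manuscript}

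\begin{document}

\begin{abstract}
Murthy asked whether every local complete intersection in affine space is a set-theoretic complete intersection. We prove this over all fields of positive characteristic for $d$-dimensional subschemes of $\mathbb{A}^N$ with $N \geq 3d+1$. In particular, every smooth affine variety over such a field is a set-theoretic complete intersection in some affine space.

The proof trivializes the conormal module on the henselization of the ideal and then patches. It has two main ingredients. In characteristic $p$, a $p$-power multiple of the class of any projective module is the class of an invertible module over a finite \'etale algebra. Dickson invariants then turn such a module into equations whose number does not depend on the degree of the algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Krull's theorem, the zero set of an ideal $I$ of height $c$ in a noetherian ring cannot be defined by fewer than $c$ equations. If $c$ equations suffice, then $I$ is called a \emph{set-theoretic complete intersection}. We say that $I$ is a \emph{local complete intersection} if it is generated by a regular sequence of length $c$ at every prime containing it. The conormal module $I/I^2$ is then projective of rank $c$. The following question goes back to Murthy \cite{MURTHY}.

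\begin{question}
Let $k$ be a field. Is every local complete intersection ideal of $k[t_1,\ldots,t_N]$ a set-theoretic complete intersection?
\end{question}

The answer is yes for curves, by work of Ferrand, Szpiro and Mohan Kumar \cite{FERRAND, SZPIRO, KUMAR}. In positive characteristic, Cowsik and Nori \cite{COWSIK_NORI} extended this to all curves. Boraty\'nski \cite{BORATYNSKI} settled the case where $I/I^2$ is free, and Bloch, Murthy and Szpiro \cite{BMS} treated smooth surfaces under additional hypotheses. For local complete intersections of arbitrary positive dimension, Lyubeznik \cite{LYUBEZNIK} showed that $N-1$ equations suffice. To our knowledge, even the following weaker question has been open in every dimension $\geq 3$ and over every field.

\begin{question}
Is every smooth affine variety a set-theoretic complete intersection in \emph{some} affine space?
\end{question}

Our main result is the following.

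\begin{thm}\label{thm:main}
Let $k$ be a field of positive characteristic and let $I \subseteq k[t_1,\ldots,t_N]$ be a local complete intersection ideal whose zero set has dimension $d$. If $N \geq 3d+1$, then $I$ is a set-theoretic complete intersection.
\end{thm}

Since the ambient space can always be enlarged, this answers Question~2 in positive characteristic. It does not settle all of Question~1: we prove nothing for $N \leq 3d$ or in characteristic zero.

Theorem~\ref{thm:main} is deduced from a statement about arbitrary affine algebras.

\begin{thm}\label{thm:general}
Let $A$ be a finitely generated algebra over a field of positive characteristic. Let $I \subseteq A$ be an ideal such that $I/I^2$ is projective over $A/I$ of constant rank $c \geq 2\dim(A/I)+1$. Then there are a projective $A$-module $Q$ of rank $c$ and a homomorphism $Q \rightarrow A$ whose image has the same radical as $I$.
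\end{thm}

The task is to thicken $I$ until its conormal module is free. There are two classical operations. Ferrand's construction replaces an invertible summand of $I/I^2$ by a tensor power, and in characteristic $p$ any summand can be replaced by its Frobenius pullback. These do not suffice. For example, the quadric $x_1y_1+x_2y_2=z(1-z)$ has trivial Picard group and reduced Grothendieck group $\mathbb{Z}$, on which Frobenius acts by $p^2$. Over it, the two operations only change classes by multiples of $p^2-1$. The next theorem supplies the missing invertible modules.

\begin{thm}\label{thm:etale}
Let $R$ be an $\Fp$-algebra and let $V$ be a projective $R$-module of constant rank $c \geq 1$. There are a finite \'etale $R$-algebra $S$, an invertible $S$-module $L$, and a power $a$ of $p$ such that
\[
[S]=ac \quad \text{and} \quad [L]=a[V] \quad \text{in } K_0(R).
\]
\end{thm}

Our strategy has parallels in Sch\"appi's work \cite{SCHAEPPI} on a different problem of Murthy, which concerns unimodular rows. One isolates the part of a problem near a closed subscheme by henselizing, makes the necessary choices in a universal example, and patches the result with the part away from the subscheme. We henselize twice, once for each of Theorems~\ref{thm:etale} and \ref{thm:general}. Sch\"appi controls the henselian part by splitting a polynomial into a monic factor and a factor congruent to $1$. Lemma~\ref{lemma:monic} plays this role here.

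The argument is modelled on proofs of the Adams conjecture. The use of Frobenius in that context is due to Quillen \cite{QUILLEN}. Theorem~\ref{thm:etale} is an algebraic counterpart of Segal's splitting \cite{SEGAL}, and its proof imitates the transfer of Becker and Gottlieb \cite{BECKER_GOTTLIEB}. For smooth varieties, Boraty\'nski \cite{BORATYNSKI_CONORMAL} had already reduced Question~1 to a problem about the normal bundle.

In \S\ref{section:loci} we deform finite zero loci into finite \'etale ones. We apply this in \S\ref{section:covers} to prove Theorem~\ref{thm:etale}, which gives no control over the degree of $S$. After some general position arguments in \S\ref{section:position}, we show in \S\ref{section:dickson} how to replace $(S,L)$ by a Frobenius operator on a module of rank $d+1$, whose Dickson invariants provide the equations we need. The remaining theorems are proved in \S\ref{section:intersections}.

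All rings are commutative, all projective modules are finitely generated, and $p$ is a fixed prime. For a power $q$ of $p$, we write $P^{(q)}$ for the pullback of $P$ along the $q$-th power map. We write $\Kt(R) \subseteq K_0(R)$ for the classes of rank zero; they are nilpotent \cite[\S II.4]{WEIBEL}. If $S$ is finite and projective over $R$, projective $S$-modules define classes in $K_0(R)$ by restriction of scalars. The powers $L^j$ of an invertible $S$-module are formed over $S$.

We use the following facts about the henselization $H$ of a ring $A$ along an ideal $I$ \cite[Tags 0A02, 0AGU, 0D4A]{STACKS}. It is the filtered colimit of the \'etale $A$-algebras $B$ with $B/IB=A/I$. The ideal $IH$ lies in the Jacobson radical, and $H/I^eH=A/I^e$ for all $e$. Projective $A/I$-modules lift to $H$, uniquely up to isomorphism.

\section{Finite zero loci}\label{section:loci}

Throughout this section, $R$ is a noetherian ring. The following objects are essentially Voevodsky's framed correspondences (see \cite{GARKUSHA_PANIN}).

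\begin{dfn}
A \emph{framed zero locus} $(B,f)$ over $R$ consists of an \'etale $R[u_1,\ldots,u_m]$-algebra $B$ and a sequence $f=(f_1,\ldots,f_m)$ in $B$ such that $B/fB$ is a finite $R$-module.
\end{dfn}

\begin{lemma}\label{lemma:flat}
Let $Y$ be smooth of relative dimension $m$ over $R$. Let $Z \subseteq Y$ be a closed subscheme which is finite over $R$ and locally defined by $m$ equations. Then $Z$ is flat over $R$, and at each point of $Z$ these equations form a regular sequence in any order.
\end{lemma}

\begin{proof}
At a point of $Z$, the local ring of the fiber of $Y$ is regular of dimension $m$. The equations form a system of parameters in it, hence a regular sequence. Both claims now follow from \cite[Corollary to Theorem~22.5]{MATSUMURA}.
\end{proof}

For a framed zero locus, each projective $B$-module $E$ thus gives a class $[E/fE] \in K_0(R)$. We want to perturb $f$ without losing finiteness. The next lemma makes this possible. Its proof is the argument of Zariski and Fujita for semiampleness \cite{FUJITA}.

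\begin{lemma}\label{lemma:monic}
Let $C$ be a finitely generated $R$-algebra and let $g \in C$ be a nonzerodivisor such that $C/g$ is finite over $R$. For all sufficiently large $e$ there is an $h \in 1+gC$ such that $C_h$ is finite over $R[g^e/h]$.
\end{lemma}

\begin{proof}
Let $X$ be a projective closure of $\Spec C$ over $R$, and let $\mathcal{I}$ be an ideal sheaf defining the boundary $X \setminus \Spec C$. Since $Z=\Spec C/g$ is finite over $R$, it is closed in $X$. It is therefore an effective Cartier divisor which misses the boundary, and we have exact sequences
\[
0 \rightarrow \mathcal{I}\bigl((e-1)Z\bigr) \rightarrow \mathcal{I}(eZ) \rightarrow \cO_Z \cdot g^{-e} \rightarrow 0 .
\]
As $Z$ is affine, the maps $H^1\bigl(X,\mathcal{I}((e-1)Z)\bigr) \rightarrow H^1\bigl(X,\mathcal{I}(eZ)\bigr)$ are surjective. These modules are noetherian, so the maps are bijective for large $e$. For such $e$, the element $g^{-e}$ lifts to a global section $w$ of $\mathcal{I}(eZ)$. On $\Spec C$ we have $w=hg^{-e}$ with $h \in 1+gC$.

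The sections $1$ and $w$ of $\cO(eZ)$ have no common zero, so they define a proper morphism $X \rightarrow \mathbb{P}^1_R$. Since $w$ vanishes on the boundary, its nonvanishing locus is $\Spec C_h$. Hence $g^e/h \colon \Spec C_h \rightarrow \mathbb{A}^1_R$ is proper. It is also affine, so it is finite.
\end{proof}

We now use the device of making a map \'etale by means of $p$-th powers, which appears in work of Abhyankar and Kedlaya (see \cite{KEDLAYA}).

\begin{prop}\label{prop:make_etale}
Let $R$ be a regular noetherian $\Fp$-algebra and let $(B,f)$ be a framed zero locus over $R$. There are a $B$-algebra $S$, finite \'etale over $R$, and a power $a$ of $p$ such that $[E \otimes_B S]=a[E/fE]$ in $K_0(R)$ for all projective $B$-modules $E$.
\end{prop}

\begin{proof}
We change one equation at a time. Fix $i$ and let $C=B/(f_j \mid j \neq i)$. By Lemma~\ref{lemma:flat}, $f_i$ is a nonzerodivisor in $C$. Lemma~\ref{lemma:monic} gives a power $e$ of $p$ and an $h \in 1+f_iB$ such that $C_h$ is finite over $R[\tau]$, where $\tau=f_i^e/h$. In particular, there is a relation
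\[
u_i^{\,r}+\textstyle\sum_{j=1}^r a_j(\tau)\,u_i^{\,r-j}=0
\]
in $C_h$, with polynomials $a_j$ over $R$. Choose a power $q \geq p$ of $p$ which exceeds all their degrees. Multiplying by $t^r$, we find that
\[
\tau^{qr}+\textstyle\sum_{j=1}^r t^ja_j(\tau)\,\tau^{q(r-j)}=0
\]
holds in $C_h[t]/(\tau^q-tu_i)$. This relation is monic in $\tau$, so the ring is finite over $R[t]$. Replacing $B$ by $B_h[t]$ and $f_i$ by $\tau^q-tu_i$ therefore gives a framed zero locus over $R[t]$.

Since $K_0(R[t])=K_0(R)$, the resulting classes of $E$ at $t=0$ and $t=1$ agree. At $t=0$ we obtain $E \otimes_B C/f_i^{eq}$. Filtering by powers of $f_i$ shows that its class is $eq[E/fE]$. At $t=1$ we obtain a framed zero locus in $B_h$ whose $i$-th equation $\tau^q-u_i$ has differential $-du_i$. The other equations are unchanged.

After doing this for $i=1,\ldots,m$, the differentials of the equations generate the module of relative differentials. The quotient $S$ by the equations is thus unramified over $R$. It is finite and flat, hence \'etale.
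\end{proof}

\section{Projective modules and \'etale covers}\label{section:covers}

In this section we prove Theorem~\ref{thm:etale}. We first record the universal example.

\begin{notation}\label{notation:universal}
Let $R_{c,m}$ be the coordinate ring of the $\Fp$-scheme of idempotent $m \times m$-matrices of rank $c$. This scheme is a torsor under a vector bundle over a Grassmannian. Hence it is smooth and connected, and $K_0(R_{c,m})$ is free abelian of finite rank. Every projective module of constant rank $c$ over an $\Fp$-algebra is a base change of the image of the universal idempotent, for some $m$.
\end{notation}

Fix a power $q$ of $p$. For a vector bundle $E$ of rank $e$ on an $\Fp$-scheme, let $\Theta(E)$ be the quotient of $\Sym(E)$ by the $q$-th powers of the local sections of $E$. It is a vector bundle of rank $q^e$, and $\Theta$ sends direct sums to tensor products. We write $\lambda_{-1}(E)=\sum_i(-1)^i[\Lambda^iE]$. The following identity is familiar from \cite{PINK_ROESSLER}.

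\begin{lemma}\label{lemma:theta}
If $Y$ is smooth and quasi-projective over $\Fp$, then $\lambda_{-1}(E^{(q)})=\lambda_{-1}(E)\,[\Theta(E)]$ in $K_0(Y)$, and $[\Theta(E)]$ is a unit in $K_0(Y)[1/p]$.
\end{lemma}

\begin{proof}
The group $K_0(Y)$ injects into $K_0$ of the scheme of decompositions of $E$ into line bundles, which is an iterated affine bundle over the flag bundle. There the identity reduces to $1-x^q=(1-x)(1+\cdots+x^{q-1})$. The second claim holds because $[\Theta(E)]-q^e$ is nilpotent.
\end{proof}

Now let $R$ be a smooth $\Fp$-algebra and let $V$ be projective of constant rank $c \geq 1$. Let $\rho \colon Y=\Proj \Sym(V) \rightarrow \Spec R$ be the projective bundle. We denote its relative cotangent and tangent bundles by $\Omega$ and $T$, and we take $q \geq \dim R$.

\begin{lemma}\label{lemma:bertini}
After tensoring $R$ with a finite field whose degree over $\Fp$ is a power of $p$, the bundle $T^{(q)}$ has a section whose zero scheme is finite over $R$.
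\end{lemma}

\begin{proof}
Put $b=\dim R+1$. By the Euler sequence, $T^{(q)}$ is a quotient of $\rho^{\ast}(V^{\vee})^{(q)} \otimes \cO(q)$. Forms of degree $q$ separate $q+1$ points. Hence there are sections $\sigma_1,\ldots,\sigma_m$ of $T^{(q)}$ whose linear combinations take arbitrary values at any $b$ distinct points of a geometric fiber of $\rho$.

The scheme of such $b$-tuples has dimension at most $\dim R+b(c-1)$, and vanishing at a given tuple imposes $b(c-1)$ independent linear conditions. So the scheme of pairs consisting of a point $a \in \mathbb{A}^m$ and a tuple of zeros of $\sum a_i\sigma_i$ has dimension at most $m+\dim R$. Over a dense open subset of $\mathbb{A}^m$, its fibers have dimension less than $b$. For $a$ in this subset, the zero scheme of $\sum a_i\sigma_i$ has no fiber of positive dimension, so it is finite over $R$. The fields in the statement have infinite union, so the subset has a point over one of them.
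\end{proof}

\begin{prop}\label{prop:framing}
Assume that $T^{(q)}$ has a section whose zero scheme $Z$ is finite over $R$. Then there are a framed zero locus $(B,f)$ over $R$, an invertible $B$-module $\Lambda$, and an integer $w$ such that $[B/fB]=q^wc$ and $[\Lambda/f\Lambda]=q^w[V]$ in $K_0(R)[1/p]$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemma:flat}, $Z$ is flat over $R$ and regularly embedded in $Y$. Its conormal bundle is $\Omega^{(q)}|_Z$, and $[\cO_Z]=\lambda_{-1}(\Omega^{(q)})$ in $K_0(Y)$.

Write $Z=\Spec C$ with $C=R[u_1,\ldots,u_m]/I$. This embedding is regular as well, and the virtual cotangent bundle does not depend on the embedding \cite[B.7.6]{FULTON}. Thus
\[
[I/I^2]-m=[\Omega^{(q)}|_Z]-[\Omega|_Z] \quad \text{in } K_0(C).
\]
Choose $W$ with $\Omega|_Z \oplus W \cong C^w$. Adding variables which map to zero adds free summands to $I/I^2$. We may therefore assume that $I/I^2 \cong U \oplus W$, where $U$ is the sum of $\Omega^{(q)}|_Z$ and a free module. Then $U \oplus W^{(q)}$ is free of rank $m$.

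Lift $U$, $W$ and $\cO(1)|_Z$ to modules $\tilde U$, $\tilde W$ and $\Lambda$ over the henselization $H$ of $R[u_1,\ldots,u_m]$ along $I$. By Nakayama's lemma, the isomorphism above lifts to a surjection $(\alpha,\beta) \colon \tilde U \oplus \tilde W \rightarrow IH$, and $\tilde U \oplus \tilde W^{(q)}$ is free. All of this descends to an \'etale $R[u_1,\ldots,u_m]$-algebra $B$ with $B/IB=C$. Let $f$ be the image of a basis under
\[
(\alpha,\beta^{(q)}) \colon \tilde U \oplus \tilde W^{(q)} \rightarrow B .
\]
The ideal $fB$ contains a power of $IB$, so $(B,f)$ is a framed zero locus.

The associated graded ring of $B$ for the $I$-adic filtration is $\Sym_C(U \oplus W)$. Locally, $fB$ has generators whose initial forms are a basis of $U$ and the $q$-th powers of a basis of $W$. These forms are a regular sequence, so the associated graded ring of $B/fB$ is $\Theta(W)$. Moreover, $[\Theta(W)]\,[\Theta(\Omega|_Z)]=q^w$. The projection formula and Lemma~\ref{lemma:theta} now give
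\[
[\Lambda^j/f\Lambda^j]=q^w\rho_{\ast}\bigl([\cO(j)]\,\lambda_{-1}(\Omega^{(q)})\,[\Theta(\Omega)]^{-1}\bigr)=q^w\rho_{\ast}\bigl([\cO(j)]\,\lambda_{-1}(\Omega)\bigr)
\]
in $K_0(R)[1/p]$. By Bott's formulas, $\rho_{\ast}[\Omega^i]=(-1)^i$ for $0 \leq i<c$, while $\rho_{\ast}[\Omega^i(1)]$ is $[V]$ for $i=0$ and zero otherwise. The cases $j=0$ and $j=1$ are therefore the two claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:etale}]
By base change we may assume that $R=R_{c,m}$. Restriction of scalars along the field extension of Lemma~\ref{lemma:bertini} multiplies classes coming from $R$ by a power of $p$. We may thus make that extension. Propositions~\ref{prop:framing} and \ref{prop:make_etale} give $S$ and $L=\Lambda \otimes_B S$ for which both equations hold in $K_0(R)[1/p]$. After replacing $(S,L)$ by a product of $p^e$ copies of itself, with $e$ large, they hold in $K_0(R)$.
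\end{proof}

\section{General position}\label{section:position}

In this section, $R$ is a finitely generated algebra over a field, which may be finite. The first lemma is a variant of an avoidance theorem of Gabber, Liu and Lorenzini \cite[\S 2]{GLL}. A set of negative dimension is understood to be empty.

\begin{lemma}\label{lemma:avoidance}
Let $T_1,\ldots,T_v \subseteq \mathbb{A}^m_R$ be closed subsets. Assume that for each maximal ideal $\fm$, some point of $(R/\fm)^m$ lies outside all of them. Then there is a section $a \in R^m$ such that $\dim a^{-1}(T_i) \leq \dim T_i-m$ for all $i$.
\end{lemma}

\begin{proof}
By B\'ezout's theorem there is an integer $b$ such that, in any fiber, the intersections of the $T_i$ with any affine subspace have at most $b$ irreducible components altogether. Let $\Sigma$ be the finite set of maximal ideals whose residue field has at most $b$ elements. For each of them fix a point outside all $T_i$. We will choose $a$ to reduce to these points, so we may delete the fibers over $\Sigma$ from the $T_i$.

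Suppose that $a_1,\ldots,a_{j-1}$ have been chosen, and let $T_i'$ be the subset of $T_i$ where the first $j-1$ coordinates take these values. It suffices to find $a_j$, with the prescribed residues on $\Sigma$, such that the hyperplane $t_j=a_j$ contains no irreducible component of any $T_i'$.

A component whose generic point lies over $\fp$ rules out at most one residue class modulo $\fp$. Thus finitely many primes $\fp \notin \Sigma$ occur, and for each at most $b<|R/\fp|$ classes are ruled out. Start with any $a_j$ having the prescribed residues, and treat these primes in turn, larger ones first. At $\fp$, there is an element outside $\fp$ which lies in all earlier primes and in all members of $\Sigma$. Adding a suitable multiple of it to $a_j$ avoids the excluded classes modulo $\fp$ and preserves the earlier conditions.
\end{proof}

For a finitely generated $R$-module $D$, let $\mu_{\fp}(D)$ be the dimension of the fiber $D(\fp)=D \otimes_R \kappa(\fp)$. We call $D$ \emph{$e$-small} if $\mu_{\fp}(D)+\dim R/\fp \leq e$ for all primes $\fp$. The next lemma belongs to the theory of basic elements \cite{EISENBUD_EVANS}. We include a proof of the form that we need.

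\begin{lemma}\label{lemma:small}
Let $D$ be $e$-small and let $E$, $E'$ be projective of constant rank $n$.
\begin{enumerate}
\item[(a)] If $n \geq e$, there is a surjection $E \rightarrow D$.
\item[(b)] If $n>e$ and $[E]=[E']$, then for any surjections $\alpha \colon E \rightarrow D$ and $\alpha' \colon E' \rightarrow D$ there is an isomorphism $\theta \colon E \rightarrow E'$ with $\alpha'\theta=\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose generators $h_1,\ldots,h_m$ of $\Hom(E,D)$ and let $T \subseteq \mathbb{A}^m_R$ be the locus where $\sum t_ih_i$ is not surjective. Its fiber over $\fp$ is empty or has codimension $n-\mu_{\fp}(D)+1>\dim R/\fp$. Hence $\dim T<m$, and Lemma~\ref{lemma:avoidance} applies.

For (b), lifting $\alpha'$ along $\alpha$ shows that $(\alpha,0)$ and $(\alpha,\alpha')$ differ by an automorphism of $E \oplus E'$. By symmetry, so do $(\alpha,0)$ and $(0,\alpha')$. Adding a common complement of $E$ and $E'$, we find $E' \oplus R^t \cong E \oplus R^t$ over $D$, where the free summands map to zero. By induction we may assume that $t=1$.

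Let $(x,a) \in E \oplus R$ be the image of $(0,1)$. It is unimodular, and $x \in \ker\alpha$. Let $y_1,\ldots,y_m$ generate $\ker\alpha$, and let $T$ be the locus where $x+a\sum t_iy_i$ vanishes in the fiber of $E$. The fiber of $T$ over $\fp$ is empty if $a \in \fp$. Otherwise it is an affine subspace of codimension $n-\mu_{\fp}(D)>\dim R/\fp$. By Lemma~\ref{lemma:avoidance}, there is a $y \in \ker\alpha$ such that $x'=x+ay$ is unimodular. Transvections over $D$ now carry $(x,a)$ to $(x',a)$, then to $(x',1)$, and then to $(0,1)$. Dividing by this element gives the isomorphism.
\end{proof}

For $D=0$, Part~(b) is Bass' cancellation theorem. We will also use Serre's theorem that every class in $\Kt(R)$ has the form $[E]-n$ with $E$ of rank $n$, for any given $n \geq \dim R$ \cite[Theorem~I.2.3]{WEIBEL}.

\section{Dickson invariants}\label{section:dickson}

Throughout this section, $R$ is a reduced finitely generated algebra of dimension $d$ over a field of characteristic $p$, and $F$ is its total ring of fractions. We put $n=d+1$. The following relation describes how a conormal module can change under thickening.

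\begin{dfn}
Let $V$ and $V'$ be projective $R$-modules of the same constant rank. We write $V \succeq V'$ if there are gradings of $V$ and $V'$ in positive degrees and a homogeneous $R$-linear map $V' \rightarrow \Sym(V)$ of degree zero such that $\Sym(V)/(V')$ is finite over $R$.
\end{dfn}

\begin{lemma}\label{lemma:frobenius_move}
Let $V$ have constant rank at least $2d+1$. Let $\eta \in \Kt(R)$ and let $\psi$ denote pullback along the $p$-th power map. Then $V \succeq V'$ for some $V'$ with $[V']=[V]+\psi\eta-\eta$.
\end{lemma}

\begin{proof}
Write $\eta=[P]-n$. Since $P$ is $(2d+1)$-small, Lemma~\ref{lemma:small}(a) gives $V \cong P \oplus W$. Take $V'=P^{(p)} \oplus W$, with the $p$-th power map $P^{(p)} \rightarrow \Sym^p(P)$ and the identity of $W$.
\end{proof}

For the rest of the section, fix a finite \'etale $R$-algebra $S$ of rank $r$ with $[S]=r$, an invertible $S$-module $L$, and a power $q \geq 3$ of $p$. Since $S$ is \'etale, the $R$-linear dual of $L^j$ is $L^{-j}$, and the Frobenius pullback $(L^j)^{(q)}$ over $R$ is $L^{qj}$.

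\begin{lemma}\label{lemma:section}
There is an $s \in L^{1-q}$ which generates $F \otimes_R L^{1-q}$ and for which the $R$-module $D=S/\fh$ is $d$-small, where $\fh=sL^{q-1}$.
\end{lemma}

\begin{proof}
Let $g_1,\ldots,g_m$ generate $L^{1-q}$ over $R$. Let $T_i \subseteq \mathbb{A}^m_R$ be the locus where $\sum t_jg_j$ vanishes on at least $i$ of the $r$ geometric sheets of $S$. It has codimension $i$ in each fiber. Each closed fiber has a rational point outside $T_1$, since invertible modules over artinian rings are free. Apply Lemma~\ref{lemma:avoidance} to the restrictions of the $T_i$ to the irreducible components of $\Spec R$.
\end{proof}

We fix such an $s$. Multiplication by $s$ is injective on each $L^j$, so $\fh \cong L^{q-1}$.

\begin{notation}\label{notation:local}
By working \emph{locally} we mean extending scalars to the completion $R'$ of the strict henselization of $R$ at a maximal ideal. These extensions are jointly faithfully flat. Locally, $S$ is a product of $r$ copies of $R'$. After choosing a basis of $L$, we can write $s=(s_1,\ldots,s_r)$ with nonzerodivisors $s_i$. We number them so that exactly $s_1,\ldots,s_{\ell}$ are non-units. Then $\ell \leq d$, and $D$ becomes $\bigoplus_{i \leq \ell}R'/s_i$. Likewise, an element $x \in L^{-1} \otimes_R P$ has components $x_1,\ldots,x_r \in R' \otimes_R P$.
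\end{notation}

The operator $v \mapsto sv^q$ on $L$ is locally diagonal with entries $s_1,\ldots,s_r$. We now construct an operator of rank $n$ with the same degenerate part. An additive map $\Phi$ is called \emph{$q$-linear} if $\Phi(av)=a^q\Phi(v)$.

\begin{prop}\label{prop:operator}
There are a projective module $P$ with $[P]-n=[L]-r$, an element $x \in L^{-1} \otimes_R P$, and a $q$-linear map $\Phi \colon P \rightarrow P$ such that locally $P$ has a basis $e_1,\ldots,e_n$ with
\[
\Phi(e_i)=s_ie_i \ \text{ and } \ e_i \equiv x_i \bmod s_i \quad (i \leq \ell), \qquad \Phi(e_i)=e_i \quad (i>\ell).
\]
\end{prop}

\begin{proof}
Choose $E$ with $[E]-n=[L^{-1}]-r$ and let $P=E^{\vee}$. The module $D_1=L^{-1}/\fh L^{-1}$ is $d$-small, so there is a surjection $\alpha \colon E \rightarrow D_1$. Lift it to a map $x \colon E \rightarrow L^{-1}$, which we regard as an element of $L^{-1} \otimes_R P$. Surjectivity of $\alpha$ means that locally $x_1,\ldots,x_{\ell}$ are part of a basis of $P$.

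Let $E' \subseteq E^{(q)}$ be the preimage of $sL^{-1}$ under $x^{(q)} \colon E^{(q)} \rightarrow L^{-q}$. Let $\alpha' \colon E' \rightarrow D_1$ be the reduction of $s^{-1}x^{(q)}$. Locally, $E'$ is defined by the conditions that the coordinates $x_1^{(q)},\ldots,x_{\ell}^{(q)}$ be divisible by $s_1,\ldots,s_{\ell}$ respectively. Hence $E'$ is projective, $\alpha'$ is surjective, and $E^{(q)}/E' \cong L^{-q}/sL^{-1}$. It follows that
\[
[E']=[E^{(q)}]-[L^{-q}]+[L^{-1}]=[E].
\]
Lemma~\ref{lemma:small}(b) gives an isomorphism $\theta \colon E \rightarrow E'$ with $\alpha'\theta=\alpha$. For $v \in P=E^{\vee}$, define $\Phi(v)=v^{(q)} \circ \theta$.

We now work locally. The matrix of $\Phi$ has determinant $s_1\cdots s_{\ell}$ up to a unit. The equation $\alpha'\theta=\alpha$ says that $\Phi(x_i)=s_ix_i+s_i^2w_i$ for $i \leq \ell$ and suitable $w_i$. Since $q \geq 3$ and $R'$ is complete, the equation
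\[
v_i=w_i+s_i^{q-2}\Phi(v_i)
\]
can be solved by iteration. Then $e_i=x_i+s_iv_i$ satisfies $\Phi(e_i)=s_ie_i$.

The elements $e_1,\ldots,e_{\ell}$ span a $\Phi$-stable direct summand $P_0$. Comparing determinants shows that the induced operator on the quotient by $P_0$ has invertible matrix. Its fixed vectors form a finite \'etale scheme, and by Lang's theorem they contain a basis, because $R'$ is strictly henselian. Let $e$ lift a member of such a basis, so that $v=\Phi(e)-e$ lies in $P_0$. Since $\Phi$ is topologically nilpotent on $P_0$, the series $e+\sum_{j \geq 0}\Phi^j(v)$ converges. Its sum is a lift fixed by $\Phi$. These lifts complete the basis.
\end{proof}

Recall that the \emph{Dickson invariants} \cite{DICKSON} are the homogeneous polynomials $\Delta_1,\ldots,\Delta_n \in \Fq[\xi_1,\ldots,\xi_n]$ defined by
\[
\prod_{\xi \in \Fq\xi_1+\cdots+\Fq\xi_n}(X-\xi)=X^{q^n}+\sum_{j=1}^n\Delta_jX^{q^{n-j}} .
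\]
Their only common zero is the origin. They are invariant under $\mathrm{GL}_n(\Fq)$, and in particular under diagonal matrices. Hence they are polynomials in $\xi_1^{q-1},\ldots,\xi_n^{q-1}$.

\begin{prop}\label{prop:dickson_move}
If $V$ has constant rank at least $2d+1$, then $V \succeq V'$ for some $V'$ with $[V']=[V]+[L^{q-1}]-[L]$.
\end{prop}

\begin{proof}
Take $P$, $x$ and $\Phi$ as in Proposition~\ref{prop:operator}. Lemma~\ref{lemma:small}(a) gives $V \cong P \oplus W$. Since $W$ has rank at least $d$, it also gives a surjection $W \rightarrow D$, which we lift to $\beta \colon W \rightarrow S$. The kernel $W'=\beta^{-1}(\fh)$ is projective, and
\[
[W']=[W]-[S]+[L^{q-1}] .
\]
Thus $V'=W' \oplus R^n$ has the required class. We give $P$ degree $1$, and $W$ and $W'$ degree $q-1$. We define the map $V' \rightarrow \Sym(V)$ separately on the two summands.

\textbf{Step 1.} Using the trace of $S$ over $R$, define
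\[
\gamma \colon S \rightarrow F \otimes_R \Sym^{q-1}(P), \qquad \gamma(b)=\tr(b\,x^{q-1}/s).
\]
It maps $\fh$ into $\Sym^{q-1}(P)$. Locally it sends the $i$-th idempotent to $x_i^{q-1}/s_i$. Map $w \in W'$ to $w-\gamma\beta(w) \in \Sym(V)$, and let $C$ be the quotient of $\Sym(V)$ by these elements. The identity of $P$ and the map $\gamma\beta$ induce a graded homomorphism $C \rightarrow F \otimes_R \Sym(P)$.

Locally, $W$ has a basis whose first members $y_1,\ldots,y_{\ell}$ map to the idempotents of $D$ and whose other members lie in $W'$. The latter, together with $s_1y_1,\ldots,s_{\ell}y_{\ell}$, form a basis of $W'$. So the defining relations of $C$ eliminate the other members. For $i \leq \ell$, the element $\gamma\beta(y_i)$ is congruent to $x_i^{q-1}/s_i$, and hence to $e_i^{q-1}/s_i$, modulo $\Sym^{q-1}(P)$. After subtracting an element of $\Sym^{q-1}(P)$ from each $y_i$, we obtain
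\[
R' \otimes_R C=R'[e_1,\ldots,e_n,y_1,\ldots,y_{\ell}]\big/\bigl(e_i^{q-1}-s_iy_i \mid i \leq \ell\bigr).
\]
This is a free $R'$-module, and it becomes $\Sym(P)$ when the $s_i$ are inverted. Hence $C \rightarrow F \otimes_R \Sym(P)$ is injective.

\textbf{Step 2.} Over $F$, the matrix of $\Phi$ is invertible, so its fixed vectors form a finite \'etale scheme of $n$-dimensional $\Fq$-vector spaces. The product of the polynomials $X-\xi$ over all fixed vectors $\xi$ descends to a polynomial
\[
X^{q^n}+\textstyle\sum_{j=1}^nz_jX^{q^{n-j}}, \qquad z_j \in F \otimes_R \Sym(P),
\]
where $z_j$ is homogeneous of degree $q^n-q^{n-j}$. We claim that the $z_j$ lie in $C$ and that $C/(z_1,\ldots,z_n)$ is finite over $R$.

Work locally, and put $y_i=e_i^{q-1}$ for $i>\ell$. After inverting $s_1,\ldots,s_{\ell}$ and adjoining $(q-1)$-st roots $\sigma_i$ of them, the fixed vectors have the $\Fq$-basis $\xi_i=e_i/\sigma_i$ for $i \leq \ell$ and $\xi_i=e_i$ for $i>\ell$. Thus $z_j=\Delta_j(\xi_1,\ldots,\xi_n)$ and $\xi_i^{q-1}=y_i$. It follows that the $z_j$ are polynomials in $y_1,\ldots,y_n$ over $\Fq$ whose only common zero is the origin. In particular, they lie in $R' \otimes_R C$. Modulo the $z_j$, all the $y_i$ are nilpotent, and hence so are all the $e_i$.

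By faithful flatness, the $z_j$ lie in $C$, and the elements of $V$ are nilpotent in $C/(z_1,\ldots,z_n)$. This proves the claim. We map the basis of $R^n$ to homogeneous lifts of the $z_j$ in $\Sym(V)$, which gives $V \succeq V'$.
\end{proof}

\section{Set-theoretic complete intersections}\label{section:intersections}

Let $A$, $I$ and $c$ be as in Theorem~\ref{thm:general}. Let $R=A/\sqrt{I}$ and let $H$ be the henselization of $A$ along $I$. Since the kernel of $A/I \rightarrow R$ is nilpotent, each projective $R$-module $V$ has a lift $\tilde V$ to $H$, unique up to isomorphism.

\begin{dfn}
A projective $R$-module $V$ of constant rank $c$ is \emph{admissible} if there is a homomorphism $\tilde V \rightarrow H$ whose image has the same radical as $IH$.
\end{dfn}

The module $R \otimes_A I/I^2$ is admissible, because a lift of $I/I^2$ maps onto $IH$ by Nakayama's lemma.

\begin{lemma}\label{lemma:admissible}
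If $V$ is admissible and $V \succeq V'$, then $V'$ is admissible.
\end{lemma}

\begin{proof}
Lift the graded pieces of $V$ and $V'$ to $H$, and then lift the homogeneous map $V' \rightarrow \Sym(V)$. The graded pieces of $\Sym(\tilde V)/(\tilde V')$ are finitely generated, so by Nakayama's lemma they vanish in large degrees. The ideal $(\tilde V')$ therefore lies between the ideal $(\tilde V)$ and a power of it. Now apply the algebra homomorphism $\Sym(\tilde V) \rightarrow H$ induced by $\tilde V \rightarrow H$.
\end{proof}

\begin{prop}\label{prop:free_admissible}
The free module $R^c$ is admissible.
\end{prop}

\begin{proof}
The admissible module $R \otimes_A I/I^2$ is the base change of the universal module $V_0$ over some ring $R_0=R_{c,m}$ of Notation~\ref{notation:universal}. Put $G=\Kt(R_0)$. Let $M$ be the set of all $\delta \in G$ with the following property: for each admissible $V$ there is an admissible $V'$ such that $[V']-[V]$ is the image of $\delta$. Then $M$ is a submonoid of $G$. It contains $(\psi-1)G$ by Lemmas~\ref{lemma:frobenius_move} and \ref{lemma:admissible}.

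By the splitting principle, $\psi$ is the $p$-th Adams operation, so $\psi(\eta) \equiv \eta^p$ modulo $p$. Thus $\psi$ is nilpotent on $G/pG$. As $G$ is free of finite rank, $(\psi-1)G$ has finite index prime to $p$. A submonoid of a finite group is a subgroup. Hence $M$ is a subgroup of $G$, of finite index $b$ prime to $p$.

Apply Theorem~\ref{thm:etale} to $V_0$ to obtain $S$, $L$ and $a$. Proposition~\ref{prop:dickson_move}, applied to their base change to $R$, shows that $[L^{q-1}]-[L] \in M$ for all powers $q \geq 3$ of $p$.

Let $\varepsilon_i \in G$ be the restriction of scalars of $([L]-1)^i \in K_0(S)$, for $i \geq 1$. These classes vanish for $i$ greater than some $\nu$, and
\[
[L^{q-1}]-[S]=\textstyle\sum_{i=1}^{\nu}\binom{q-1}{i}\varepsilon_i .
\]
Choose $q$ such that $q-1$ is divisible by the prime-to-$p$ part of $b\cdot\nu!$. Then $b$ divides each of these binomial coefficients, so $[L^{q-1}]-[S] \in M$. It follows that
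\[
a(c-[V_0])=[S]-[L] \in M .
\]
Since $a$ is prime to $b$, we conclude that $c-[V_0] \in M$. Thus there is an admissible module of class $c$. It is free by Bass' cancellation theorem, because $c>\dim R$.
\end{proof}

It remains to patch the equations on the henselization with the unit ideal on the complement. This step is due to Boraty\'nski \cite{BORATYNSKI}. It relies on Suslin's theorem \cite{SUSLIN} that, for any unimodular row $(f_1,\ldots,f_c)$, the row $(f_1^{(c-1)!},f_2,\ldots,f_c)$ is the first row of an invertible matrix.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Proposition~\ref{prop:free_admissible}, some ideal $(g_1,\ldots,g_c) \subseteq H$ has the same radical as $IH$. It contains $I^eH$ for some $e$, so its preimage $J \subseteq A$ satisfies $I^e \subseteq J \subseteq \sqrt{I}$. Choose $f_i \in A$ congruent to $g_i$ modulo $I^{2e}H$. Since $A/I^{2e}=H/I^{2e}H$, we have
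\[
J=(f_1,\ldots,f_c)+J^2 .
\]
By Nakayama's lemma there is an $h \in J$ with $(1-h)J \subseteq (f_1,\ldots,f_c)$.

The row $(f_1,\ldots,f_c)$ is unimodular over $A_{h(1-h)}$. Hence $(f_1^{(c-1)!},f_2,\ldots,f_c)$ is the first row of some $\sigma \in \mathrm{GL}_c(A_{h(1-h)})$. Patch $A_{1-h}^c$ and $A_h^c$ along $\sigma$ to obtain a projective $A$-module $Q$ of rank $c$. The linear form on $A_{1-h}^c$ given by this first row agrees on the overlap with the first coordinate of $A_h^c$. Together they define a homomorphism $Q \rightarrow A$.

Over $A_{1-h}$, the image has the same radical as $(f_1,\ldots,f_c)_{1-h}=J_{1-h}$. Over $A_h$, both the image and $J$ are the unit ideal. So the image has the same radical as $J$, and hence as $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The module $I/I^2$ is projective of rank $c=N-d \geq 2d+1$, so Theorem~\ref{thm:general} applies. The module $Q$ is free by the Quillen--Suslin theorem \cite{LAM}. The images of a basis of $Q$ are $c$ polynomials which generate $I$ up to radical.
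\end{proof}

\begin{rmk}
Theorem~\ref{thm:etale} is false over $\mathbb{C}$. The quadric of the introduction is simply connected and has trivial Picard group, so invertible modules over its finite \'etale covers are free, while its reduced Grothendieck group is $\mathbb{Z}$. A proof of Theorem~\ref{thm:main} in characteristic zero would therefore need a substitute for \S\ref{section:covers} as well as for the Dickson invariants.
\end{rmk}

\end{document}
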